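\documentclass[11pt]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bR}{\mathbb R}
\newcommand{\bS}{\mathbb S}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\bv}{\mathbf v}
\newcommand{\ud}{\,\mathrm d}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\title{Multi-solitons for wave maps in dimension $1+2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the energy-critical wave maps equation with values in the two-sphere, outside the equivariant setting.
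Given finitely many harmonic maps which differ from a common constant by square-integrable functions, and any distinct velocities,
we construct a finite energy solution which converges in the energy norm to the superposition of the Lorentz-transformed harmonic maps.
There is no condition on their number, their orientations or their directions of motion.
For harmonic maps of degree $\pm1$, whose tails are not square-integrable,
we construct two-solitons with any relative speed and a slowly varying scale.
\end{abstract}

\maketitle

\section{Introduction}
\subsection{Setting of the problem}
Let $\bS^2\subset\bR^3$ be the unit sphere and $N:=(0,0,1)$.
Wave maps $u:\bR^{1+2}\to\bS^2$ are the critical points of the action
$\frac12\iint(|\partial_tu|^2-|\nabla u|^2)\ud x\ud t$. They solve
\begin{equation}\label{eq:wm}
\partial_t^2u-\Delta u=\big(|\nabla u|^2-|\partial_tu|^2\big)u .
\end{equation}
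We write $\partial u:=(\partial_tu,\nabla u)$. The energy $E(u):=\frac12\int_{\bR^2}|\partial u|^2\ud x$ is conserved,
and it is unchanged by the scaling $u\mapsto u(\lambda t,\lambda x)$.
Finite energy solutions are defined in Section~\ref{ssec:cauchy}.

The non-constant static solutions of finite energy are harmonic maps, which we call \emph{lumps}.
In stereographic coordinates a lump $Q$ is a rational function of $x_1+ix_2$ or of $x_1-ix_2$, see \cite{SU,EW}.
Hence it has a degree $d\ne0$, the energy $4\pi|d|$, and a limit $Q(\infty)$.
There is an integer $1\le k\le|d|$, the \emph{order} of $Q$, such that
\begin{equation}\label{eq:order}
|Q(x)-Q(\infty)|\simeq|x|^{-k},\qquad|\nabla Q(x)|\lesssim|x|^{-k-1}\qquad\text{as }|x|\to\infty .
\end{equation}
Thus $Q-Q(\infty)\in L^2$ if and only if $k\ge2$.
The lumps of degree $1$ are the maps $OQ_*((\cdot-a)/\lambda)$ with $O\in SO(3)$, $a\in\bR^2$, $\lambda>0$, where
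\[
Q_*(x):=\frac{(2x_1,\,-2x_2,\,|x|^2-1)}{1+|x|^2}.
\]

Equation \eqref{eq:wm} is Lorentz invariant. For $v\in\bR^2$ with $|v|<1$, let $\gamma:=(1-|v|^2)^{-1/2}$ and let
\begin{equation}\label{eq:boost}
t':=\gamma(t-v\cdot x),\qquad x':=x+\frac{\gamma^2}{1+\gamma}(v\cdot x)v-\gamma vt
\end{equation}
be the coordinates of the frame moving with velocity $v$.
Each lump yields a travelling wave
\[
Q[v](t,x):=Q(x'),
\]
of energy $4\pi|d|\gamma$.
The soliton resolution conjecture predicts that a global solution splits, for large times, into rescaled travelling waves and radiation.
The converse problem asks which collections of travelling waves do occur.
We address it for lumps with distinct velocities and no radiation.

\subsection{Statement of the results and comments}
Our main result concerns lumps with square-integrable tails.

\begin{theorem}\label{thm:main}
Let $K\ge1$ and $k\ge2$. Let $Q_1,\dots,Q_K$ be lumps of order at least $k$ with $Q_j(\infty)=N$,
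and let $v_1,\dots,v_K\in\bR^2$ be distinct, with $|v_j|<1$.
There exist $T,C>0$ and a finite energy solution $u$ of \eqref{eq:wm} on $(T,\infty)\times\bR^2$ such that
\begin{equation}\label{eq:main}
\Big\|\partial u(t)-\sum_{j=1}^K\partial Q_j[v_j](t)\Big\|_{L^2(\bR^2)}\le C\,t^{1-k}\qquad\text{for all }t>T .
\end{equation}
\end{theorem}

The lumps of least energy have degree $\pm1$, hence order $1$. For them we treat the case $K=2$ in the centre of mass frame.
We put $Q_{\lambda,O}:=OQ_*(\cdot/\lambda)$ and $e_1:=(1,0)$.

\begin{theorem}\label{thm:one}
Let $v\in(0,1)$ and $\kappa\in(0,1)$. Let $\iota$ be one of the two maps $x\mapsto-x$ and $(x_1,x_2)\mapsto(-x_1,x_2)$.
There exist $C>0$ and a finite energy solution $u$ of \eqref{eq:wm} on $(1,\infty)\times\bR^2$ with the following property.
For every $t>1$ there are $O\in SO(3)$ and $\lambda\in[C^{-1}t^{-\kappa},Ct^{\kappa}]$ such that
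\begin{equation}\label{eq:one}
\big\|\partial u(t)-\partial\big(Q_{\lambda,O}[ve_1]+Q_{\lambda,O}[ve_1]\circ\iota\big)(t)\big\|_{L^2(\bR^2)}\le C\,t^{\kappa-1}.
\end{equation}
Here $\iota$ acts on the space variable, and the derivatives are taken with $\lambda$ and $O$ frozen.
\end{theorem}

\begin{remark}
Translates and dilates of a lump are lumps of the same order, so Theorem~\ref{thm:main} prescribes the positions and the scales as well.
Lumps of order at least $2$ exist in every degree $d$ with $|d|\ge2$.
Therefore every finite list of such degrees, with any signs, is realised with every list of distinct velocities.
\end{remark}

\begin{remark}
In Theorem~\ref{thm:one}, the first choice of $\iota$ gives two lumps of degree $1$, and the second gives lumps of degrees $1$ and $-1$.
Any two distinct velocities take the form $\pm ve_1$ in a suitable Lorentz frame.
\end{remark}

\begin{remark}
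We do not prove that these solutions are smooth or unique.
We also leave open the general configurations containing lumps of order $1$.
The symmetry in Theorem~\ref{thm:one} is used to prevent one lump from collapsing while the other keeps its size.
\end{remark}

\subsection{Comparison with previous works}
For equivariant wave maps, soliton resolution is proved in \cite{DKMM,JL}.
Solutions with one concentrating lump were constructed in \cite{KST,RS,RR}, and solutions with two concentric lumps in \cite{Jen,JK}.
In that setting all the lumps are at rest at the origin.
Without symmetry, Lorentz-transformed lumps appear in the decompositions of \cite{ST,Gri,DJKM}.
We are not aware of any earlier construction of a wave map containing, for all large times, two lumps in relative motion.
The closest results concern the semilinear energy-critical wave equation, for which multi-solitons were constructed
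by Martel and Merle \cite{MM} and Yuan \cite{Yuan} in dimension $5$, and by Kadar \cite{Kad} in dimension $3$; see also the classification \cite{MM26}.

Our energy estimate has a counterpart in the construction of multi-kinks by Chen and Jendrej \cite{CJ}.
They treat the multi-soliton as a final value problem in a norm weighted in time, and their key estimate is \cite[Lemma~3.1]{CJ}.
There, one functional, equal near each kink to the energy in the rest frame of that kink, controls everything except the neutral directions.
The latter are then recovered by integrating from $t=\infty$. (Functionals of this kind go back to \cite{MMT,CM}.)
In \cite{CJ} the weights are exponential, so errors of relative size $1/t$ are harmless and the estimate feeds a contraction.
For lumps the weights are polynomial and there is no spectral gap. We use a similar mechanism, with three differences.

First, we use it at the nonlinear level, through the identity of Belavin and Polyakov \cite{BP}.
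All the neutral directions are then controlled at once by an $L^2$ norm, and Theorem~\ref{thm:main} needs no modulation.
The price is that we pass to the limit by compactness, as in \cite{Merle,Martel}, instead of by contraction.

Second, the constant in front of the $1/t$ error now matters.
Working on hyperboloids makes it close to $2$ for all velocities.
The underlying identity is the monotonicity formula used in \cite{ST} for the analysis of blow-up.
For Theorem~\ref{thm:one} we use the multiplier of \cite{MM}, which makes the constant close to $1$.

Third, the coercivity must hold with an arbitrarily small loss. This is Proposition~\ref{prop:neck}, the main new ingredient.
It exploits the fact that $1/z$ is not square-integrable near $z=0$.
The same logarithmic divergence, at infinity, is familiar from the adiabatic motion of lumps \cite{Ward}.

\section{Lumps, multi-lumps and their coercivity properties}
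We denote by $B_R$ the disc of radius $R$ centred at the origin.

\subsection{Finite energy solutions}\label{ssec:cauchy}
We rely on the small data theory. Part (i) below is due to Tao \cite{Tao}, and parts (ii) and (iii) to Tataru \cite{Tat}.

\begin{theorem}\label{thm:small}
There exist $\epsilon_0>0$ and $s\in(0,1)$ such that the following holds for data $(u_0,u_1)$ with $|u_0|=1$ and $u_0\cdot u_1=0$,
of energy at most $\epsilon_0$, which equal a constant pair $(p,0)$ outside a compact set.
\begin{enumerate}[(i)]
\item Smooth data give a global smooth solution of \eqref{eq:wm}.
\item General data give a global solution with $\partial u\in C(\bR;L^2)$, which is the unique limit of smooth solutions in the energy norm, locally uniformly in time.
\item For two such solutions with the same $p$, the norm of $(u-\tilde u,\partial_tu-\partial_t\tilde u)(t)$ in $\dot H^s\times\dot H^{s-1}$
is bounded by a constant times its value at $t=0$.
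\end{enumerate}
\end{theorem}

\begin{definition}
A map $u:I\times\bR^2\to\bS^2$ is a \emph{finite energy solution} if $\partial u\in C(I;L^2)$ and,
near every point, $u$ coincides with a time translate of a solution given by Theorem~\ref{thm:small}\,(ii).
\end{definition}

We use the Minkowski metric $g$ of signature $(-,+,+)$ and the tensor
\[
T_{\alpha\beta}:=\partial_\alpha u\cdot\partial_\beta u-\tfrac12g_{\alpha\beta}\,\partial^\mu u\cdot\partial_\mu u ,
\]
which is divergence free for smooth solutions.
The \emph{flux} of a vector field $V$ through a spacelike surface $\Sigma$ with future unit normal $\nu$ is $\Phi_\Sigma(V):=\int_\Sigma T(V,\nu)$.
If $\Sigma_-$ and $\Sigma_+$ bound a region $\Omega$ from below and above, and $\partial u$ has bounded support in $\Omega$, then
\begin{equation}\label{eq:div}
\Phi_{\Sigma_+}(V)-\Phi_{\Sigma_-}(V)=-\int_\Omega T^{\alpha\beta}\partial_\alpha V_\beta .
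\end{equation}

We also use the following standard fact.
\begin{enumerate}
\item[(E)] If $u:\overline{B_{2R}}\to\bS^2$ is smooth and $\epsilon:=\int_{B_{2R}\setminus B_R}|\nabla u|^2$ is small,
then $u|_{B_R}$ has a smooth $\bS^2$-valued extension which is constant outside $B_{4R}$ and has energy $O(\epsilon)$ outside $B_R$.
\end{enumerate}
Indeed, on some circle of radius between $R$ and $2R$ we have $\int|\partial_\theta u|^2\ud\theta\lesssim\epsilon$.
Outside this circle one interpolates linearly to a point of its image, projects to $\bS^2$ and smooths.

The next two lemmas hold for a small absolute constant $\epsilon_1>0$.

\begin{lemma}\label{lem:cont}
Let $u$ be a smooth solution near a truncated closed forward light cone with its vertex $q$ removed.
Suppose that $\Phi_\Sigma(\bv)\le\epsilon_1$ for some spacelike section $\Sigma$ of the cone and some constant future unit timelike vector $\bv$.
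Then $u$ extends smoothly to a neighbourhood of $q$.
\end{lemma}
\begin{proof}
By Lorentz invariance we may take $\bv=\partial_t$. By the energy inequality, a horizontal section below $\Sigma$ has energy at most $\epsilon_1$,
so a slightly larger disc has energy at most $2\epsilon_1$.
Reflect $u$ in the boundary circle, smooth, apply (E), and cut off $\partial_tu$ near that circle.
This gives data as in Theorem~\ref{thm:small}\,(i). By finite speed of propagation, their solution extends $u$ near $q$.
\end{proof}

\begin{lemma}\label{lem:compact}
Let $I$ be an open interval. Let $u_n$ be smooth solutions with bounded energies, defined on any given compact $J\subset I$ for large $n$.
Suppose that for each such $J$ there is $\delta>0$ such that, for large $n$ and $t\in J$, the energy of $u_n(t)$ in every disc of radius $\delta$ is at most $\epsilon_1$.
Then there is a finite energy solution $u$ such that, along a subsequence, $\partial u_n(t)\rightharpoonup\partial u(t)$ in $L^2$ for every $t\in I$.
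\end{lemma}
\begin{proof}
By the Arzel\`a--Ascoli theorem we may assume that $u_n\to u$ in $C_{\rm loc}(I;L^2_{\rm loc})$. Fix $(t_0,x_0)$.
By (E), there are smooth data of energy at most $\epsilon_0$ which agree with those of $u_n(t_0)$ on $B(x_0,\delta/4)$ and equal $(p_n,0)$ outside $B(x_0,2\delta)$.
After passing to a subsequence and applying rotations which tend to the identity, $p_n$ does not depend on $n$ and the data converge weakly in the energy space.
By compactness of the embedding, they converge strongly in $\dot H^s\times\dot H^{s-1}$.
By Theorem~\ref{thm:small}\,(iii), their solutions converge to the solution with the limiting data.
By finite speed of propagation, this solution equals $u$ near $(t_0,x_0)$, and $\partial u_n(t)\rightharpoonup\partial u(t)$ there.
The limit does not depend on the last subsequence, so the weak convergence holds everywhere.

Thus $\partial u\in C(I;L^2_{\rm loc})\cap L^\infty(I;L^2)$, and $u$ satisfies the local conservation law of energy.
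That law makes the energy outside large discs small, locally uniformly in time. Hence $\partial u\in C(I;L^2)$.
\end{proof}

\subsection{Stationary solutions}
For a map $u$ from a planar domain to $\bS^2$, set
\[
\omega(u):=u\cdot(\partial_1u\times\partial_2u),\qquad b(u):=\partial_1u+u\times\partial_2u .
\]
Then $\omega(u)$ is the pull-back of the area form, $|\omega(u)|\le\frac12|\nabla u|^2$, and we have the identity of \cite{BP}:
\begin{equation}\label{eq:bog}
\tfrac12|\nabla u|^2=\omega(u)+\tfrac12|b(u)|^2 .
\end{equation}
Lumps of positive degree solve $b(Q)=0$. In particular all lumps are weakly conformal.

\begin{lemma}\label{lem:area}
If $u:\overline{B_\rho}\to\bS^2$ is smooth and $p\in\bR^3$, then
\[
\dist\Big(\int_{B_\rho}\omega(u),\,4\pi\bZ\Big)\le C\int_{\partial B_\rho}|u-p|\,|\partial_\ell u|\ud\ell,
\]
where $\ell$ is the arclength and $C$ is absolute.
\end{lemma}
\begin{proof}
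Let $q$ be a point of $u(\partial B_\rho)$ closest to $p$. Then $|u-q|\le2|u-p|$ on the circle,
so it suffices to prove the bound with $L:=\int|u-q||\partial_\ell u|\ud\ell$ on the right.
This is trivial if $L\ge\frac12$. Otherwise $|u-q|^2\le2L<1$ on the circle.
On the cap $\{|y-q|<1\}$ the area form has a primitive $\alpha$ with $|\alpha(y)|\le C|y-q|$,
and $\int_{B_\rho}\omega(u)-\int_{\partial B_\rho}u^*\alpha\in4\pi\bZ$.
\end{proof}

Taking $p$ on the curve and choosing a good radius in $(R,2R)$, we obtain
\begin{equation}\label{eq:degree}
\dist\Big(\int_{B_\rho}\omega(u),\,4\pi\bZ\Big)\le C\int_{B_{2R}\setminus B_R}|\nabla u|^2\qquad\text{for all }\rho\in[R,2R].
\end{equation}

The following lemma upgrades closeness to a lump from $L^2$ to the energy norm.

\begin{lemma}\label{lem:close}
Let $Q$ be a lump of degree $d$ and order at least $k$. Let $R\ge1$, and let $0\le\phi\le1$ be a smooth compactly supported function with $\phi=1$ on $B_R$ and $|\nabla\phi|\le C_0/R$.
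Then, for every smooth $\bS^2$-valued map $u$,
\[
\int\phi|\nabla(u-Q)|^2\le\int\phi|\nabla u|^2-8\pi|d|+C\big(R^{-2k}+\|u-Q\|^2_{L^2(\supp\phi)}\big),
\]
where $C$ depends only on $Q$ and $C_0$.
\end{lemma}
\begin{proof}
Let $h:=u-Q$. We have $\Delta Q=-|\nabla Q|^2Q$ and $2Q\cdot h=-|h|^2$. An integration by parts gives
\[
\int\phi|\nabla h|^2=\int\phi|\nabla u|^2-\int\phi|\nabla Q|^2+\int\phi|\nabla Q|^2|h|^2+2\int(\nabla\phi\cdot\nabla Q)\cdot h .
\]
It remains to use \eqref{eq:order}, the boundedness of $\nabla Q$ and $\int|\nabla Q|^2=8\pi|d|$.
\end{proof}

For Theorem~\ref{thm:one} we also need the rigidity theorem of Bernand-Mantel, Muratov and Simon.

\begin{theorem}[\cite{BMS}]\label{thm:rigid}
There is $C>0$ such that, for every finite energy map $u:\bR^2\to\bS^2$ of degree $1$,
\[
\inf_Q\int|\nabla(u-Q)|^2\le C\Big(\int|\nabla u|^2-8\pi\Big),
\]
where the infimum is over the lumps of degree $1$.
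\end{theorem}

\subsection{Coercivity near a static lump}
On a disc, the energy of a map can be less than $4\pi|d|$, because part of the area is carried by the tail.
We show that this deficit is small compared with the $L^2$ norm of the tail, provided that the tail is long.

\begin{proposition}\label{prop:neck}
For all $d\in\bZ\setminus\{0\}$ and $\eta>0$ there exist $\sigma\in(0,1)$ and $\epsilon>0$ with the following property.
Let $R>0$ and $A:=B_{2R}\setminus B_{\sigma R}$. If $u:\overline{B_{2R}}\to\bS^2$ is smooth and
\begin{equation}\label{eq:neckhyp}
\int_A|\nabla u|^2\le\epsilon,\qquad\Big|\int_{B_R}\omega(u)-4\pi d\Big|\le1,
\end{equation}
then
\[
\frac12\int_{B_R}|\nabla u|^2\ge4\pi|d|-\eta\Big(\int_{B_{2R}\setminus B_R}|\nabla u|^2+\frac1{R^2}\int_A|u-N|^2\Big).
\]
\end{proposition}
\begin{proof}
By scaling and reflection we may take $R=1$ and $d>0$.
Suppose that the claim fails for maps $u_n$, with $\sigma_n\to0$ and $\epsilon_n\to0$.
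Let $G_n^2$ be the expression in the last parentheses, and set
\[
\cA_n(\rho):=4\pi d-\int_{B_\rho}\omega(u_n).
\]
For $\rho\in[\sigma_n,2]$ we have $|\cA_n(\rho)|\le1+\epsilon_n$, so $|\cA_n(\rho)|$ is the distance estimated in Lemma~\ref{lem:area}.
Since $\omega\le\frac12|\nabla u|^2$, the failure of the claim implies
\begin{equation}\label{eq:fail}
\cA_n(\rho)>\eta G_n^2\qquad\text{for all }\rho\in[\sigma_n,1].
\end{equation}
In this proof $C$ denotes absolute constants.

\smallskip\noindent\textbf{Step 1} (the maps are almost holomorphic).
By \eqref{eq:degree}, $|\cA_n(1)|+|\cA_n(2)|\le C\min(G_n^2,\epsilon_n)$. With \eqref{eq:fail}, this gives $G_n>0$ and $G_n\to0$.
By \eqref{eq:bog},
\[
\frac12\int_{B_1}|b(u_n)|^2=\frac12\int_{B_1}|\nabla u_n|^2-4\pi d+\cA_n(1)\le CG_n^2 .
\]
Hence $\|b(u_n)\|_{L^2(B_2)}\le CG_n$. Using \eqref{eq:bog} again, we get
\begin{equation}\label{eq:outer}
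\frac12\int_{B_2\setminus B_\rho}|\nabla u_n|^2\le CG_n^2+\cA_n(\rho)\qquad\text{for all }\rho\in[\sigma_n,2].
\end{equation}

\smallskip\noindent\textbf{Step 2} (oscillation on small annuli).
Fix $r\in(0,\frac12)$ and take $n$ so large that $\sigma_n<r$.
Let $\phi$ be the radial function which vanishes on $B_r$, equals $1$ outside $B_{2r}$ and is affine in $|x|$ in between. Set
\[
\Theta_n(r):=\frac1r\inf_{p\in\bR^3}\|u_n-p\|_{L^2(B_{2r}\setminus B_r)} .
\]
Lemma~\ref{lem:area} and the Cauchy--Schwarz inequality give
\[
\int_r^{2r}\cA_n(\rho)\ud(\phi^2)(\rho)\le C\,\Theta_n(r)\,\|\phi\nabla u_n\|_{L^2(B_2)} .
\]
We integrate \eqref{eq:outer} and \eqref{eq:fail} against the probability measure $\mathrm d(\phi^2)$, and find
\begin{equation}\label{eq:cacc}
\|\phi\nabla u_n\|_{L^2(B_2)}\le C\big(G_n+\Theta_n(r)\big),\qquad\eta G_n^2\le C\,\Theta_n(r)\big(G_n+\Theta_n(r)\big).
\end{equation}
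The second inequality shows that
\begin{equation}\label{eq:theta}
\Theta_n(r)\ge c\,G_n,\qquad\text{with }c>0\text{ independent of }r\text{ and }n .
\end{equation}

\smallskip\noindent\textbf{Step 3} (removal of the singularity).
Let $w_n:=(u_n-N)/G_n$. Its norm in $L^2(B_2\setminus B_{\sigma_n})$ is at most $1$, so $\Theta_n(r)\le G_n/r$.
By \eqref{eq:cacc}, $w_n$ is bounded in $H^1(B_2\setminus B_{2r})$ for each $r$.
A subsequence converges to some $w\in L^2(B_2)$, weakly in $H^1_{\rm loc}$ and strongly in $L^2_{\rm loc}$ on $B_2\setminus\{0\}$.
Since $w_n\cdot N=-\frac12G_n|w_n|^2$, we have $w\cdot N=0$, and we identify $w$ with the complex function $w^1+iw^2$.

Next, $u_n\to N$ in $L^2$, so
\[
G_n^{-1}b(u_n)=\partial_1w_n+u_n\times\partial_2w_n\longrightarrow\partial_1w+i\partial_2w
\]
in distributions on $B_2\setminus\{0\}$. By Step 1, $\bar\partial w=\beta$ on the punctured disc, for some $\beta\in L^2(B_2)$.
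The Cauchy transform of $\beta$ belongs to $H^1(B_2)$. Its difference with $w$ is holomorphic on the punctured disc and square-integrable,
so its singularity is removable. Therefore $w\in H^1(B_1)$.
Passing to the limit in \eqref{eq:theta} and using the Poincar\'e inequality, we obtain
\[
c\le\frac1r\inf_p\|w-p\|_{L^2(B_{2r}\setminus B_r)}\le C\|\nabla w\|_{L^2(B_{2r}\setminus B_r)} .
\]
The right-hand side tends to $0$ as $r\to0$, a contradiction.
\end{proof}

\begin{remark}\label{rem:degree}
We always take $\epsilon$ small. By \eqref{eq:degree}, if $u$ and $R$ vary continuously and the first condition in \eqref{eq:neckhyp} holds throughout,
then the second condition persists as soon as it holds initially.
\end{remark}

\subsection{Coercivity near a moving lump}
Let $(t',x')$ be given by \eqref{eq:boost}. Let $\Sigma=\{t'=h(x')\}$ be a spacelike graph, and let $\tilde u(x'):=u|_{t'=h(x')}$.
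On $\Sigma$, the normal times the area element is $(1,\nabla h)\ud x'$. Completing the square, we find for any function $\phi$
\begin{equation}\label{eq:graph}
\Phi_\Sigma(\phi\,\partial_{t'})=\frac12\int\phi\,\Big(\big(1-|\nabla h|^2\big)|\partial_{t'}u|^2+|\nabla\tilde u|^2\Big)\ud x' .
\end{equation}
So, on any spacelike surface, the energy measured in the frame of a lump is a non-negative kinetic term plus a flat Dirichlet integral.
Proposition~\ref{prop:neck} and Lemma~\ref{lem:close} apply to the latter.

\subsection{Coercivity near a multi-lump}\label{ssec:multi}
Let $Q_j$ and $v_j$ be as in Theorem~\ref{thm:main}, and let $d_j$ be the degree of $Q_j$.
Let $(t_j,x_j)$ be the coordinates \eqref{eq:boost} for $v=v_j$, and $\bv_j:=\partial_{t_j}$.
Inside the forward light cone we set
\[
\tau:=\sqrt{t^2-|x|^2},\qquad\varrho_j:=|x_j|/\tau .
\]
Let $\Sigma_\tau$ be the level sets of $\tau$. Their unit normal is $\nu=(t,x)/\tau$, and we write $e:=T(\nu,\nu)$.
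Let $u_j(\tau,x_j)$ denote $u$ in the coordinates $(\tau,x_j)$.
For $h=(\tau^2+|x_j|^2)^{1/2}$, formula \eqref{eq:graph} becomes
\begin{equation}\label{eq:hyp}
\Phi_{\Sigma_\tau}(\phi\,\bv_j)=\frac12\int\phi\,\big(|\partial_\tau u_j|^2+|\nabla u_j|^2\big)\ud x_j .
\end{equation}
Until the end of Section~\ref{ssec:energy}, the letter $C$ denotes constants which depend only on $K$.

Let $\eta>0$ be small. Choose $r_*\in(0,\eta)$ such that the cones $\{\varrho_j\le r_*\}$ are disjoint.
Then choose $r\in(0,r_*/4)$ and a smooth function $0\le\zeta\le1$ with
\[
\zeta=1\text{ on }[0,r],\qquad\zeta=0\text{ on }[r_*,\infty),\qquad|\varrho\,\zeta'(\varrho)|\le\eta .
\]
This is possible when $\log(r_*/r)$ is large. We define
\[
V:=\nu+\sum_{j=1}^K\zeta(\varrho_j)(\bv_j-\nu),\qquad\cF(\tau):=\Phi_{\Sigma_\tau}(V)-4\pi\sum_{j=1}^K|d_j| .
\]
Let $\Sigma_\tau^{\rm out}$ be the part of $\Sigma_\tau$ where $\varrho_j>r$ for all $j$, and set
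\[
\cG(\tau):=\frac12\sum_{j=1}^K\int_{B_{r\tau}}|\partial_\tau u_j|^2+\int_{\Sigma_\tau^{\rm out}}e,\qquad
\cD_j(\tau):=\frac12\int_{B_{r\tau}}|\nabla u_j|^2-4\pi|d_j| .
\]
Since $T(\bv_j,\nu)\le Ce$ for $\varrho_j\le1$, formula \eqref{eq:hyp} gives
\begin{equation}\label{eq:Gcontrols}
\int_{B_{2r\tau}}|\partial_\tau u_j|^2+\int_{B_{2r\tau}\setminus B_{r\tau}}|\nabla u_j|^2\le C\cG .
\end{equation}
Let $\sigma,\epsilon$ be given by Proposition~\ref{prop:neck} with $\eta r^2$ in place of $\eta$, small enough to serve for all the degrees $d_j$. Put
\[
A_\tau:=B_{2r\tau}\setminus B_{\sigma r\tau},\qquad\cN(\tau)^2:=\frac1{\tau^2}\sum_{j=1}^K\int_{A_\tau}|u_j-N|^2 .
\]

\begin{proposition}\label{prop:coer}
Let $\eta$ be small enough, depending only on $K$. Let $u$ be a smooth solution near $\Sigma_\tau$, equal to $N$ outside a bounded set.
Suppose that each $u_j(\tau)$ satisfies \eqref{eq:neckhyp} with $R=r\tau$ and $d=d_j$. Then
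\begin{equation}\label{eq:coer}
\tfrac9{10}\,\cG\le\cF+\eta\cN^2,\qquad\cD_j\le\cF+\eta\cN^2,\qquad\tau\cF'\ge-3\big(\cF+\eta\cN^2\big).
\end{equation}
\end{proposition}
\begin{proof}
For $\varrho_j\le1$, in the coordinates $(t_j,x_j)$, we have $|\bv_j-\nu|\le C\varrho_j$, $|\partial\varrho_j|\le C/\tau$ and $|T_{\alpha\beta}|\le Ce$.
Hence $T(V,\nu)\ge(1-C\eta)e$ everywhere. Where $\varrho_j\le r$ we have $V=\bv_j$, so \eqref{eq:hyp} yields
\[
\cF\ge(1-C\eta)\cG+\sum_j\cD_j .
\]
Proposition~\ref{prop:neck} and \eqref{eq:Gcontrols} give
\[
\cD_j\ge-C\eta\,\cG-\frac{\eta}{\tau^2}\int_{A_\tau}|u_j-N|^2 .
\]
The first two inequalities in \eqref{eq:coer} follow.

For the third, we have $\partial_\alpha\nu_\beta=\tau^{-1}(g_{\alpha\beta}+\nu_\alpha\nu_\beta)$.
In two space dimensions, the trace of $T$ over the tangent plane of $\Sigma_\tau$ is $|\partial_\nu u|^2$. Therefore
\[
T^{\alpha\beta}\partial_\alpha V_\beta=\frac1\tau\Big(1-\sum_j\zeta(\varrho_j)\Big)|\partial_\nu u|^2
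+O\Big(\frac e\tau\sum_j\varrho_j|\zeta'(\varrho_j)|\Big).
\]
This vanishes where $\varrho_j<r$ for some $j$, and is at most $(2+C\eta)e/\tau$ elsewhere.
Since $\tau$ has a unit gradient, \eqref{eq:div} gives $\tau\cF'\ge-(2+C\eta)\cG$. We conclude by the first inequality.
\end{proof}

\section{Proofs of the main results}
\subsection{Energy estimates}\label{ssec:energy}
We keep the notation of Section~\ref{ssec:multi}. Let $S$ be a large final time, and let $\Pi(y):=y/|y|$.
Let $0\le\chi\le1$ be smooth, equal to $1$ on $B_{2r}$ and supported in $B_{4r}$.
We prescribe smooth data on $\Sigma_S$ by
\begin{equation}\label{eq:data}
u_j(S,\cdot)=\Pi\big(N+\chi(\cdot/S)(Q_j-N)\big),\qquad\partial_\tau u_j(S,\cdot)=0\qquad\text{on }B_{4rS},
\end{equation}
and by $(N,0)$ on the rest of $\Sigma_S$.
Let $u=u^S$ be the smooth solution issued from these data towards the past.
It equals $N$ outside the causal past of the compact set $\Sigma_S\cap\bigcup_j\{\varrho_j\le4r\}$.
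Below, implicit constants never depend on $S$ or on $T_0$.

\begin{proposition}\label{prop:boot}
There is $T_0$ such that, for all $S>T_0$, the solution $u$ is smooth on $\{T_0\le\tau\le S\}$ and satisfies $\cG(\tau)\lesssim\tau^{-2k}$ there.
\end{proposition}
\begin{proof}
We denote by $C'$ constants which may depend on the lumps, the velocities and $\eta$, but not on the number $M$ introduced below.
By \eqref{eq:order}, $|\cF(S)|+\cG(S)\le C'S^{-2k}$.
Let $(\tau_*,S]$, with $\tau_*\ge T_0/2$, be the largest interval on which $u$ is smooth and
\begin{equation}\label{eq:boot}
\cG(\tau)\le M\tau^{-2k},\qquad\int_{A_\tau}|\nabla u_j|^2\le\epsilon\quad\text{for all }j .
\end{equation}
It is not empty if $M$ and $T_0$ are large. By Remark~\ref{rem:degree}, Proposition~\ref{prop:coer} applies on it.

\smallskip\noindent\textbf{Step 1} (neutral directions).
We integrate $\partial_\tau u_j$ from $\tau$ to $S$ at fixed $x_j$.
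The discs $B_{2r\tau}$ increase with $\tau$, and $u_j(S)=Q_j$ on $B_{2rS}$. By \eqref{eq:Gcontrols} and $k\ge2$,
\begin{equation}\label{eq:L2}
\|u_j(\tau)-Q_j\|_{L^2(B_{2r\tau})}\le\int_\tau^S\|\partial_\tau u_j(\tau')\|_{L^2(B_{2r\tau'})}\ud\tau'\le C\sqrt M\,\tau^{1-k}.
\end{equation}
Together with \eqref{eq:order}, this gives $\cN^2\le(CM+C')\tau^{-2k}$.

\smallskip\noindent\textbf{Step 2} (integration of the functional).
By \eqref{eq:coer}, $(\tau^3\cF)'\ge-3\eta(CM+C')\tau^{2-2k}$. Since $2k-3\ge1$, integration from $\tau$ to $S$ yields
\[
\tau^3\cF(\tau)\le C'S^{3-2k}+3\eta(CM+C')\tau^{3-2k}\le(C\eta M+C')\tau^{3-2k}.
\]
Using \eqref{eq:coer} again, we obtain
\begin{equation}\label{eq:improved}
\cG\le(C\eta M+C')\tau^{-2k},\qquad\cD_j\le(C\eta M+C')\tau^{-2k}.
\end{equation}
We fix $\eta$ so that $C\eta\le\frac14$, and then $M\ge4C'$. This improves the first bound in \eqref{eq:boot} by a factor $2$.

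\smallskip\noindent\textbf{Step 3} (continuation).
Apply Lemma~\ref{lem:close} with a cut-off equal to $1$ on $B_{r\tau}$ and supported in $B_{2r\tau}$.
By \eqref{eq:Gcontrols}, \eqref{eq:L2} and \eqref{eq:improved},
\begin{equation}\label{eq:H1}
\int_{B_{r\tau}}|\nabla(u_j-Q_j)|^2\lesssim\tau^{2-2k}.
\end{equation}
For large $T_0$, this bound, \eqref{eq:Gcontrols} and \eqref{eq:order} improve the second inequality in \eqref{eq:boot}.

Now let $q\in\Sigma_{\tau_*}$. As $\tau\downarrow\tau_*$, the section of the forward cone of $q$ by $\Sigma_\tau$ shrinks to a point.
By \eqref{eq:boot}, \eqref{eq:H1} and the boundedness of $\nabla Q_j$, the flux of $\nu(q)$ through this section is $O(T_0^{2-2k})+o(1)$.
For large $T_0$, Lemma~\ref{lem:cont} shows that $u$ extends smoothly near $q$.
Since $u=N$ outside a compact set, $u$ extends across $\Sigma_{\tau_*}$. Hence $\tau_*=T_0/2$.
\end{proof}

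\subsection{Return to horizontal slices and conclusion}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $0\le\phi\le1$ be smooth, equal to $1$ on $[0,r]$ and to $0$ on $[2r,\infty)$.
Put $\phi_j:=\phi(\varrho_j)$, extended by zero outside the light cone, and $\phi_0:=1-\sum_j\phi_j$.
Let $\gamma_*$ be the maximum of $t/\tau$ on the cones $\{\varrho_j\le r_*\}$, and let $T:=2\gamma_*T_0$.

\smallskip\noindent\textbf{Step 1} (away from the lumps).
For $t_*\ge T$, consider the region
\[
\Omega(t_*):=\big\{t_*\le t\le\sqrt{S^2+|x|^2}\big\}.
\]
In this region, the derivatives of $\phi_0,\dots,\phi_K$ are $O(1/\tau)$.
They are supported where $\tau\ge t_*/\gamma_*$ and $r\le\varrho_j\le2r$ for some $j$.
Thus Proposition~\ref{prop:boot} gives
\begin{equation}\label{eq:bulk}
\int_{\Omega(t_*)}|\partial\phi_i|\,|\partial u|^2\lesssim\int_{t_*/\gamma_*}^\infty\tau^{-2k}\,\frac{\mathrm d\tau}\tau\lesssim t_*^{-2k}\qquad(0\le i\le K).
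\end{equation}
If $t_*>\gamma_*S$, then $u=N$ on $\Omega(t_*)$. Otherwise the flux of $\phi_0\partial_t$ through $\Sigma_S$ is $O(S^{-2k})=O(t_*^{-2k})$.
Hence, as long as $u$ is smooth on $\Omega(t_*)$, \eqref{eq:div} and \eqref{eq:bulk} yield
\begin{equation}\label{eq:ext}
\int_{\Omega(t_*)\cap\{t=t_*\}}\phi_0\,|\partial u|^2\ud x\lesssim t_*^{-2k}.
\end{equation}
Near any point of $\Omega(T)$ not covered by Proposition~\ref{prop:boot} we have $\phi_0=1$.
For large $T_0$, \eqref{eq:ext} and Lemma~\ref{lem:cont} therefore show that $u$ remains smooth as $t_*$ decreases to $T$.
In particular, $u$ is smooth on $(T,S]\times\bR^2$.

\smallskip\noindent\textbf{Step 2} (near the lumps).
Fix $t_*\in(T,S]$ and $j\in\{1,\dots,K\}$. By \eqref{eq:hyp} and \eqref{eq:data}, the flux of $\phi_j\bv_j$ through $\Sigma_S$ is at most $4\pi|d_j|$.
The plane $\{t=t_*\}$ is a graph over $x_j$ of slope $|v_j|$. Let $\tilde u_j(x_j)$ be the restriction of $u$ to it.
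By \eqref{eq:div}, \eqref{eq:bulk} and \eqref{eq:graph},
\[
\int\phi_j\Big(\big(1-|v_j|^2\big)|\partial_{t_j}u|^2+|\nabla\tilde u_j|^2\Big)\ud x_j\le8\pi|d_j|+O(t_*^{-2k}).
\]
On this plane, the points of $\supp\phi_j$ satisfy $\tau\ge t_*/\gamma_*$ and $|x_j|\le2r\tau$.
Integrating $\partial_\tau u_j$ at fixed $x_j$, as in \eqref{eq:L2}, we get $\|\tilde u_j-Q_j\|_{L^2(\supp\phi_j)}\lesssim t_*^{1-k}$.
Lemma~\ref{lem:close}, with $R\simeq t_*$, now gives
\[
\int\phi_j\big(|\partial_{t_j}u|^2+|\nabla(\tilde u_j-Q_j)|^2\big)\ud x_j\lesssim t_*^{2-2k}.
\]
The vector $\partial_{t_j}$ is transverse to the plane and annihilates $Q_j[v_j]$. Hence
\[
\int\phi_j\,|\partial(u-Q_j[v_j])(t_*)|^2\ud x\lesssim t_*^{2-2k}.
\]

\smallskip\noindent\textbf{Step 3} (the limit).
By \eqref{eq:order}, we have $\int(1-\phi_j)|\partial Q_j[v_j](t)|^2\ud x\lesssim t^{-2k}$.
Combined with Steps 1 and 2, this shows that $u^S$ satisfies \eqref{eq:main} for $T<t\le S$, with a constant independent of $S$ and $T_0$.
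The functions $\partial Q_j[v_j]$ are bounded. So, for large $T_0$, the family $u^S$ satisfies the assumptions of Lemma~\ref{lem:compact} as $S\to\infty$.
The limit is a finite energy solution, and it satisfies \eqref{eq:main} by weak lower semicontinuity.
\end{proof}

\subsection{Lumps of degree one}
We now work on horizontal slices. No limiting scale is prescribed; instead we follow the $L^2$ norm of the tail.

\begin{proof}[Proof of Theorem~\ref{thm:one}]
Let $x':=(\gamma(x_1-vt),x_2)$ and $\bar u(t,x'):=u(t,x)$. In this proof $e:=\frac12|\partial u|^2$.
We consider solutions satisfying $u\circ\iota=u$.

\smallskip\noindent\textbf{Step 1} (the functional).
Let $r\in(0,v/4)$. Let $\theta$ be the odd function with $\theta(y)=vy/(v-r)$ for $0\le y\le v-r$ and $\theta(y)=v$ for $y\ge v-r$. Set
\begin{gather*}
f:=e+\theta(x_1/t)\,\partial_tu\cdot\partial_1u,\qquad\cF:=\gamma\int_{x_1>0}f\ud x-4\pi,\\
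\cG:=\frac12\int_{B_{rt}}|\partial_t\bar u|^2\ud x'+\gamma\int_{x_1>0,\ |x'|>rt}f\ud x,\qquad
\cD:=\frac12\int_{B_{rt}}|\nabla\bar u|^2\ud x'-4\pi .
\end{gather*}
We have $f\ge(1-v)e$ everywhere, and $f=\frac12|\partial_t\bar u|^2+\frac12|\nabla\bar u|^2$ for $|x'|\le rt$. Hence $\cF=\cG+\cD$.
By symmetry, $\cF+4\pi=\frac\gamma2\int_{\bR^2}f$. The conservation laws of energy and momentum give
\[
t\cF'=-\frac\gamma2\,\frac v{v-r}\int_{|x_1|<(v-r)t}\Big(\frac12|\partial_tu|^2+\frac12|\partial_1u|^2+\frac{x_1}t\,\partial_tu\cdot\partial_1u-\frac12|\partial_2u|^2\Big)\ud x .
\]
In this strip $|\theta(x_1/t)-x_1/t|\le r$, so the integrand is at most $(1+\frac r{1-v})f$.
We fix $r$, depending only on $v$, so small that
\begin{equation}\label{eq:F1}
t\cF'\ge-\tfrac54\,\cG .
\end{equation}
Until Step 6, implicit constants depend only on $v$.

Let $0\le\phi\le1$ be smooth and radial, equal to $1$ on $B_{2r}$ and supported in $B_{3r}$. Define $m,\mu\ge0$ by
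\[
m(t)^2:=\int\phi(x'/t)\,|\bar u-N|^2\ud x',\qquad\mu(t):=m(t)/t .
\]
Let $0\le\chi\le1$ be smooth, equal to $1$ on $B_{3r}$ and supported in $B_{4r}$. At a large time $S$ we prescribe
\[
\bar u=\Pi\big(N+\chi(\cdot/S)(Q_*-N)\big),\qquad\partial_t\bar u=0\qquad\text{for }x_1\ge0,
\]
and extend these data by the symmetry $\iota$. The smooth solution keeps the symmetry, and
\begin{equation}\label{eq:init}
|\cF(S)|+\cG(S)\lesssim S^{-2},\qquad\mu(S)^2\simeq S^{-2}\log S .
\end{equation}

We choose parameters in the following order: a small $\eta$; the numbers $\sigma,\epsilon$ of Proposition~\ref{prop:neck} for $d=1$ and for $\eta^2$ in place of $\eta$;
a small $\mu_0$; and a large $S$, with $\log S\ge\eta^{-2}$ in particular.
Let $(t_*,S]$ be the largest interval of positive times on which $u$ is smooth, $\mu<\mu_0$, and
\begin{equation}\label{eq:boot1}
\cG\le\eta\mu^2,\qquad|tm'|\le\tfrac1{10}m,\qquad\int_{B_{2rt}\setminus B_{\sigma rt}}|\nabla\bar u|^2\le\epsilon .
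\end{equation}
All these inequalities are strict at $t=S$. On this interval we have
\begin{equation}\label{eq:mono}
\mu(t')\le\mu(t)\,(t/t')^{9/10}\qquad\text{for }t\le t'\le S .
\end{equation}

\smallskip\noindent\textbf{Step 2} (slow variation of $m$).
Let $\hat u(t,y):=\bar u(t,ty)$. On the annulus $r<|y|<3r$ we have $\|\partial_t\hat u\|_{L^2}\lesssim\sqrt{\cG}/t$ and $\|\hat u(S)-N\|_{L^2}\lesssim1/S$.
We integrate from $t$ to $S$ and use \eqref{eq:init}--\eqref{eq:mono}. Returning to the variable $x'$, we get
\begin{equation}\label{eq:ann}
\|\bar u-N\|_{L^2(B_{3rt}\setminus B_{rt})}\lesssim\sqrt\eta\,m .
\end{equation}
Differentiating $m^2$, we find $|(m^2)'|\lesssim m\sqrt\cG+\eta m^2/t$. Hence
\begin{equation}\label{eq:slow}
|tm'|\lesssim\sqrt\eta\,m ,
\end{equation}
which improves the second bound in \eqref{eq:boot1}.

\smallskip\noindent\textbf{Step 3} (integration of the functional).
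By Remark~\ref{rem:degree} and Proposition~\ref{prop:neck}, $\cD\ge-O(\eta^2\mu^2)$. Thus $\cG\le\cF+O(\eta^2\mu^2)$, and \eqref{eq:F1} gives
\[
(t^{5/4}\cF)'\ge-O\big(\eta^2t^{1/4}\mu^2\big).
\]
By \eqref{eq:mono}, $\int_t^S(t')^{1/4}\mu(t')^2\ud t'\lesssim t^{5/4}\mu(t)^2$.
By \eqref{eq:init} and \eqref{eq:mono}, $S^{5/4}|\cF(S)|\lesssim\eta^2t^{5/4}\mu(t)^2$. Therefore $\cF\le O(\eta^2\mu^2)$, and
\begin{equation}\label{eq:GD}
\cG+|\cD|\lesssim\eta^2\mu^2 .
\end{equation}
This improves the first bound in \eqref{eq:boot1}.

\smallskip\noindent\textbf{Step 4} (the scale).
By (E), the restriction of $\bar u(t)$ to $B_{rt}$ extends to a map of degree $1$ whose energy outside $B_{rt}$ is $O(\cG)$.
Theorem~\ref{thm:rigid} and \eqref{eq:GD} provide a lump $Q=OQ_*((\cdot-a)/\lambda)$ such that
\begin{equation}\label{eq:near}
\|\partial_t\bar u\|_{L^2(B_{3rt})}+\|\nabla(\bar u-Q)\|_{L^2(B_{3rt})}+\|\nabla Q\|_{L^2(\bR^2\setminus B_{rt})}\lesssim\eta\mu .
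\end{equation}
The bound on the last term forces $|a|\le rt$ and $\lambda\lesssim\eta m$.
Consequently $\|Q-Q(\infty)\|_{L^2(B_{3rt}\setminus B_{2rt})}\lesssim\eta m$.
We apply to $h:=(\bar u-N)-(Q-Q(\infty))$ the Poincar\'e inequality
\[
\|h\|_{L^2(B_{3rt})}\lesssim t\|\nabla h\|_{L^2(B_{3rt})}+\|h\|_{L^2(B_{3rt}\setminus B_{2rt})} .
\]
By \eqref{eq:ann} and \eqref{eq:near}, the right-hand side is $O(\sqrt\eta\,m)$.
The norm of $Q-Q(\infty)$ in $L^2(B_{2rt})$, and in $L^2(B_{3rt})$, is comparable to $\lambda\sqrt{\log(t/\lambda)}$. For small $\eta$ we conclude that
\begin{equation}\label{eq:scale}
m\simeq\lambda\sqrt{\log(t/\lambda)},\qquad\text{hence}\qquad\lambda\simeq\frac m{\sqrt{\log(1/\mu)}} .
\end{equation}

\smallskip\noindent\textbf{Step 5} (the centre).
Let $p:=-\partial_tu\cdot\nabla u$ be the momentum density, and set
\[
P:=\int\phi(x'/t)\,(p-ve\,e_1)\ud x,\qquad Y:=\int\phi(x'/t)\,(x-vte_1)\,e\ud x .
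\]
The conservation laws give $|P'|\lesssim\cG/t$ and $|Y'-P|\lesssim\cG$.
For the travelling wave $Q[ve_1]$, conformality gives $p=ve\,e_1$ and $e=e_Q:=\frac{\gamma^2}2|\nabla Q|^2$, a function which is radial about $x'=a$.
Hence $P(S)=Y(S)=0$. Integrating twice and using \eqref{eq:mono}, we get $|Y|\lesssim t\mu^2$. Equivalently,
\[
\Big|\int\phi(x'/t)\,x'e\ud x'\Big|\lesssim t\mu^2 .
\]
By \eqref{eq:scale}, $\||x'|\nabla Q\|_{L^2(B_{3rt})}\lesssim|a|+m$.
So, by \eqref{eq:near}, replacing $e$ with $e_Q$ in the last integral changes it by $O((|a|+m)\mu+t\mu^2)$.
Since $\phi(x'/t)=1$ on $B(a,rt)$, radial symmetry gives
\[
\int\phi(x'/t)\,x'e_Q\ud x'=a\int\phi(x'/t)\,e_Q\ud x'+O(\lambda^2/t),
\]
and the integral on the right is bounded below. As $\mu<\mu_0$ is small, we obtain
\begin{equation}\label{eq:centre}
|a|\lesssim t\mu^2 .
\end{equation}
For $\mu_0$ small compared with $\sigma$ and $\epsilon$, the bounds \eqref{eq:near}, \eqref{eq:centre} and $\lambda\lesssim t\mu$ improve the third inequality in \eqref{eq:boot1}.

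\smallskip\noindent\textbf{Step 6} (conclusion).
By \eqref{eq:scale} and \eqref{eq:centre}, replacing $a$ with $0$ changes $\nabla Q$ in $L^2$ by $O(|a|/\lambda)=O(\mu\sqrt{\log(1/\mu)})$.
Using \eqref{eq:GD}, \eqref{eq:near} and the symmetry, we arrive at
\begin{equation}\label{eq:final}
\big\|\partial u(t)-\partial\big(Q_{\lambda,O}[ve_1]+Q_{\lambda,O}[ve_1]\circ\iota\big)(t)\big\|_{L^2}\lesssim\mu\sqrt{\log(1/\mu)} .
\end{equation}
By \eqref{eq:mono} and $\mu<\mu_0$, we have $t_*>0$. By \eqref{eq:slow} and \eqref{eq:scale}, $\lambda$ is bounded below on $(t_*,S]$.
If $\mu_0$ is small, \eqref{eq:final} and Lemma~\ref{lem:cont} then show that $u$ extends smoothly beyond $t_*$.
All the bounds in \eqref{eq:boot1} have been improved, so $\mu(t_*)=\mu_0$.
Since $\mu(S)\to0$, \eqref{eq:slow} implies that $S/t_*\to\infty$ as $S\to\infty$.

Consider the rescaled solutions $u(t_*t,t_*x)$, defined for $1\le t\le S/t_*$. The estimates above are scale invariant, and now $m(1)=\mu_0$.
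If $\eta$ is small in terms of $\kappa$ and $v$, then \eqref{eq:slow} gives
\[
\mu_0t^{-\kappa/2}\le m(t)\le\mu_0t^{\kappa/2}.
\]
By \eqref{eq:scale} and \eqref{eq:final}, the rescaled solutions satisfy \eqref{eq:one} and the stated bounds on $\lambda$, uniformly in $S$.
Since the right-hand side of \eqref{eq:final} is small, they also satisfy the assumptions of Lemma~\ref{lem:compact}.
Let $u$ be their limit. For each fixed $t$, the parameters $(\lambda,O)$ converge along a further subsequence,
and \eqref{eq:one} follows by weak lower semicontinuity.
\end{proof}

\end{document}
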